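\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ques}[thm]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathbb G}
\newcommand{\E}{\mathbb R^3}
\newcommand{\su}{\subseteq}
\newcommand{\pa}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\e}{\epsilon}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[Multiple Points in 3-Space]{Multiple Points in 3-Space and the Topological Tverberg Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We settle the topological Tverberg conjecture in dimension three. We show that if $r$ is not a prime power, then there is a continuous map of the $4(r-1)$-dimensional simplex into $\E$ in which no $r$ pairwise disjoint faces have a common image point. Hence in every dimension $d\geq 3$ the conjecture holds precisely when $r$ is a prime power. Earlier counterexamples required $d\geq 2r$.

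The proof labels triple points of surfaces by winding numbers, and cancels them by means of relations in a non-Abelian group.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

A basic question about surfaces in $\E$ is which of their multiple points can be avoided. The approach of Nowik [N1] is to label each multiple point by its degree, to read off relations among the labelled points from local models, and to compute the universal Abelian group so presented. For immersions of a closed orientable surface this leads to all finite order invariants ([N1], [N2]). We apply the approach to many surfaces at once, the label now being a vector of winding numbers, and by this we solve the topological Tverberg problem in $\E$.

A continuous map from the simplex $\Delta^N$ to $\R^d$ is an \emph{almost $r$-embedding} if no $r$ pairwise disjoint faces have a common image point. The topological Tverberg conjecture asserts that there is no such map for $N=(d+1)(r-1)$. It is true when $r$ is a prime [BSS] or a prime power ([O], [V]). For the other values of $r$, counterexamples with $d\geq 3r+1$ were obtained in [F], [BFZ], by combining the $r$-fold Whitney trick of [MW] with [O] and with a reduction appearing also in [G]. The bound was lowered to $3r$ in [MW] and to $2r+1$ in [AMSW]; the value $2r$ is also reported, see [BFZ]. These methods need faces of codimension at least two, which forces $d$ to grow with $r$. Our main result (Theorem \ref{t1}) is:
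\begin{quote}
\emph{If $r$ is not a prime power, then there is an almost $r$-embedding $\Delta^{4(r-1)}\to\E$.}
\end{quote}
For $r=6$ this is a map $\Delta^{20}\to\E$, where the lowest dimension previously reported was 12. The result decides the conjecture for all $r$ and all $d\geq 3$ (Theorem \ref{t2}). We do not treat $d=2$.

Apart from the scheme of [N1], we borrow the following. The passage to winding numbers is due to Sch\"oneborn and Ziegler [SZ]. That non prime powers enter through a greatest common divisor of binomial coefficients goes back to \"Ozaydin [O]; see also [AKS]. Our base piece is a variant of Sierksma's configuration of clusters, and our exchange piece is a form of van Kampen's finger move. Our gates serve the purpose that piping and unpiping serve in [MW]. The main new difficulty is that the triangles of the simplex must remain discs, so the relations must hold in a non-Abelian group. This is overcome in Proposition \ref{product}.

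The paper is organized as follows. In Section \ref{A} we reduce the problem to one about triple points of a family of spheres. In Section \ref{B} we define the groups in which these points are counted, and prove the relations we need. In Section \ref{C} we construct a map whose bad triple points lie on disjoint discs, and spell a trivial word on each disc. In Section \ref{D} we turn a trivial word into a planar diagram. In Section \ref{E} we use the diagrams to remove the bad points. Section \ref{F} deals with higher dimensions.

\section{Multiple points}\label{A}

Let $k=r-1\geq 3$ and $\Delta=\Delta^{4k}$. Maps and chains are piecewise linear unless stated otherwise, and chains have integer coefficients.

\begin{dfn}
Let $f$ be a map of the 2-skeleton of $\Delta$ into $\E$. The \emph{shadow} of a face $\sigma$ of dimension at most 2 is $f(\sigma)$. The shadow of a 3-face $\sigma$ is $f(\pa\sigma)$ together with all points around which $f|_{\pa\sigma}$ has non-zero winding number. A point is \emph{bad} if it lies in the shadows of $r$ pairwise disjoint faces.
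\end{dfn}

The following is proved in [SZ]. We recall the argument.

\begin{lemma}\label{winding}
If some $f$ has no bad points, then there is an almost $r$-embedding $\Delta\to\E$.
\end{lemma}

\begin{proof}
Shadows are compact, and a small perturbation of $f$ keeps each shadow within a small neighborhood of the old one. So we may assume that $f$ is in general position. Then pairwise disjoint faces of dimension at most 2 have no common image point if their codimensions in $\E$ add up to more than 3, and have finitely many if the sum is 3. Let $Y$ be the finite set of all points of the latter kind.

The complement of a finite set in $\E$ is simply connected, so by the Hurewicz theorem its $\pi_2$ is detected by winding numbers. We may therefore extend $f$ over each 3-face so as to miss all points of $Y$ outside its shadow. Extend continuously over the remaining faces in any way.

Suppose pairwise disjoint faces $\sigma_1,\dots,\sigma_r$ have a common image point $p$. Counting vertices gives $\sum(3-\dim\sigma_m)\geq 4r-(4k+1)=3$. By general position, no $\sigma_m$ has dimension greater than 3, and $p\in Y$. So $p$ lies in all $r$ shadows, a contradiction.
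\end{proof}

We divide the vertices of $\Delta$ into a set $V$ of $2k+1$ \emph{letters}, $k$ \emph{neutral} vertices, and $k$ \emph{colors} $c_1,\dots,c_k$. Fix a flat triangle $\Theta\su\E$ with vertices $o,n,c$.

\begin{dfn}
A \emph{family of spheres} consists of a map $S_x$ into $\E$, for each letter $x$, of the boundary of a tetrahedron $[x,o,n,c]$, which is the inclusion on $\Theta=[o,n,c]$. Its other three faces are singular discs:
\[
\text{the \emph{page} }\Pi_x=[x,o,n],\qquad
\text{the \emph{walls} }\al_x=[x,n,c],\ \ \be_x=[x,o,c].
\]
We require that they meet $\Theta$ only in the sides $on$, $nc$, $oc$ respectively. The spheres are oriented so as to agree on $\Theta$. The \emph{body} $K_x$ is the image of $S_x$ together with all points around which $S_x$ has non-zero winding number.
\end{dfn}

A family of spheres determines a map $f_0$ of the 2-skeleton. Here $x,x'$ denote letters and $\nu$ a neutral vertex. Send $x$ to $S_x(x)$, all neutral vertices to $n$, and all colors to $c$. Send the edge $xx'$ through $o$, along the edges $xo$ and $ox'$ of the spheres. Send $x\nu$, $xc_i$, $\nu c_i$ to the edges $xn$, $xc$, $nc$. The other edges are mapped by constants. Next send
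\[
xx'\nu\mapsto \Pi_x\cup_{on}\Pi_{x'},\qquad
xx'c_i\mapsto \be_x\cup_{oc}\be_{x'},\qquad
x\nu c_i\mapsto\al_x .
\]
The boundary of any other triangle runs back and forth along a tree made of the edges above, and we contract it within that tree. One checks directly:
\begin{equation}\label{chains}
\parbox{0.8\textwidth}{The boundary of the 3-face $xx'\nu c_i$ is mapped to the cycle $\pm(S_x-S_{x'})$. The boundary of every other 3-face is mapped to the zero chain.}
\end{equation}

\begin{lemma}\label{three}
A bad point of $f_0$ lies on a page, on an $\al$-wall and on a $\be$-wall. It is not in $\Theta$, and it lies in at least $r$ of the bodies.
\end{lemma}

\begin{proof}
Among $k+1$ pairwise disjoint faces, one has no color, one has at most one letter, and one has no neutral vertex. By (\ref{chains}) their shadows lie respectively in the union of the pages, of the $\al$-walls, and of the $\be$-walls. The three sides of $\Theta$ have no common point, so the bad point is not in $\Theta$. Outside $\Theta$, the shadow of $\sigma$ is contained in the union of the bodies of the letters of $\sigma$.
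\end{proof}

\section{Relations}\label{B}

Let $U$ be a set of $2k$ letters. We identify each letter with a basis vector of $\Z^U$. For $A\su U$ let $\one_A$ be the sum of the letters of $A$, and let $\one=\one_U$.

\begin{dfn}\label{gamma}
The group $\Gamma(U)$ has generators $\Lambda(t_1,\dots,t_k)$, $t_i\in\Z^U$, and the following relations:
\begin{enumerate}
\item[(R1)] $\Lambda(\dots,t+t',\dots)=\Lambda(\dots,t,\dots)\,\Lambda(\dots,t',\dots)$, in each slot.
\item[(R2)] $\Lambda(t_1,\dots,t_k)=1$ if two of the $t_i$ are the same letter.
\item[(R3)] $\Lambda(t_1,\dots,t_k)=1$ if some $t_i$ is $\one$.
\end{enumerate}
For $A\su U$ we write $\Phi(A)=\Lambda(\one_A,\dots,\one_A)$.
\end{dfn}

We call a function $F:(\Z^U)^k\to\Gamma(U)$ \emph{admissible} if it satisfies (R1) and (R2) in place of $\Lambda$. A \emph{monomial} is a $k$-tuple of letters. By (R1), each value of $F$ can be expanded, slot after slot, into a product of powers of its values on monomials.

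\begin{lemma}\label{commute}
Let $F$ be admissible.
\begin{enumerate}
\item Two values of $F$ whose arguments differ in at most two slots commute.
\item Display three of the slots, the others being fixed. If $x$ is a letter, then $F(t,x,p)$ commutes with $F(t',q,x)$ for all $t,t',p,q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is classical: expanding $F(s+s',t+t')$ in the two possible orders shows that $F(s,t')$ and $F(s',t)$ commute.

For (2), let $g=F(t,x,p)$. Since $F(t,x,x)=1$, we also have $g=F(t,x,p+x)$. By (1), $g$ commutes both with $F(t',q,p)$ and with $F(t',q,p+x)$. So it commutes with $F(t',q,x)$.
\end{proof}

For $M=(t_1,\dots,t_k)$ and a letter $x$, let $M^x$ be obtained by setting the $x$-coordinate of each $t_i$ to 0. Define
\[
\pa_xF(M)=F(M^x)^{-1}F(M).
\]

\begin{lemma}\label{derivative}
If $F$ is admissible, then so is $\pa_xF$.
\end{lemma}

\begin{proof}
If $M$ has the same letter in two slots, then $M^x$ has that letter or 0 in those slots. So (R2) holds for $\pa_xF$.

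Write $t_i=s_i+m_ix$, where $M^x=(s_1,\dots,s_k)$, and let
\[
F_i=F(s_1,\dots,s_{i-1},x,s_{i+1},\dots,s_k).
\]
Expand $F(M)$ accordingly. Factors with $x$ in two slots are trivial, and the remaining factors commute by Lemma \ref{commute}(1). Hence
\[
\pa_xF(M)=F_1^{m_1}\cdots F_k^{m_k}.
\]
We check (R1) in the first slot, the others being the same. Let $t_1$ vary, with $t_2,\dots,t_k$ fixed. Then $F_1$ and $m_2,\dots,m_k$ are constant, so each factor $F_i^{m_i}$ is a homomorphism in $t_1$. It remains to see that all values of these homomorphisms commute. The element $F_1$ commutes with all values of $F_i$ by Lemma \ref{commute}(1). For distinct $i,j>1$, all values of $F_i$ commute with all values of $F_j$ by Lemma \ref{commute}(2), applied to the slots $1,i,j$.
\end{proof}

\begin{prop}\label{product}
The following hold in $\Gamma(U)$.
\begin{enumerate}
\item $\Phi(A)=\Phi(U-A)^{(-1)^k}$ for every $A\su U$.
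\item If $C\su U$ and $|C|>k$, then the product of the $\Phi(A)$ over all $k$-element subsets $A\su C$, taken in a suitable order, is $1$.
\end{enumerate}
\end{prop}

\begin{proof}
Since $\one_A=\one-\one_{U-A}$, part (1) follows by applying (R1) and (R3) in each slot.

For (2), order the letters. For $Y=\{x_1<\dots<x_m\}$ let $\Lambda_Y=\pa_{x_m}\cdots\pa_{x_1}\Lambda$. It is admissible by Lemma \ref{derivative}. If $M$ is a monomial and $F$ is admissible, then $\pa_xF(M)$ equals $F(M)$ when $x$ occurs in $M$, and equals 1 otherwise. So on monomials $\Lambda_Y(M)=\Lambda(M)$ if all letters of $Y$ occur in $M$, and $\Lambda_Y(M)=1$ otherwise.

Apply the identity $F(M)=F(M^x)\,\pa_xF(M)$ to $\Phi(C)$, then to both resulting factors, and so on, for the letters $x\in C$ in increasing order. We obtain, with the factors in some order,
\[
\Phi(C)=\prod_{Y\su C}\Lambda_Y(\one_Y,\dots,\one_Y).
\]
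Expand the factor belonging to $Y$ over the monomials in $Y^k$. If $|Y|>k$, then each monomial misses a letter of $Y$, so the factor is 1. If $|Y|<k$, then each monomial repeats a letter, so again the factor is 1. If $|Y|=k$, then each monomial either uses all of $Y$ or repeats a letter. In this case $\Lambda_Y$ and $\Lambda$ agree on all of $Y^k$, and the factor is $\Phi(Y)$.

So the product in (2) equals $\Phi(C)$. Finally $\Phi(U-C)=1$ by (R2), since $|U-C|<k$, and so $\Phi(C)=1$ by (1).
\end{proof}

For $y\in V$ let $\Gamma_y=\Gamma(V-y)$. For an $r$-element set $B\su V$ containing $y$, we denote the generator $\Phi(B-y)$ of $\Gamma_y$ by $[y,B]$. Proposition \ref{product}, with $|A|=k$ in part (1), provides words in the symbols $[y,B]$ which are trivial in $\Gamma_y$. We call them the \emph{$y$-relators}.

Let $\G$ be the Abelian group with one generator $[B]$ for each $r$-element set $B\su V$, and with the relations obtained from the $y$-relators, for all $y$, by replacing $[y,B]$ with $[B]$.

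\begin{prop}\label{trivial}
If $r$ is not a prime power, then $\G=0$.
\end{prop}

\begin{proof}
For $|A|=k$ and $y\notin A$, the first kind of relator gives $[A\cup y]=(-1)^k[V-A]$. The right hand side does not depend on $y$, so all generators are equal to a single element $g$. The second kind of relator gives $\binom{k+j}{j}g=0$ for $1\leq j\leq k$.

Let $p$ be any prime, and write $r=p^sm$ with $p\nmid m$. Then $m>1$, so $p^s\leq k$. We have
\[
\sum_{j\geq 0}\binom{k+j}{j}z^j=(1-z)^{-r}\equiv(1-z^{p^s})^{-m}\pmod p .
\]
So the coefficient with $j=p^s$ is congruent to $m$, and is not divisible by $p$. The numbers $\binom{k+j}{j}$, $1\leq j\leq k$, therefore have greatest common divisor 1.
\end{proof}

\begin{remark}
If $r$ is a power of $p$, then the same congruence shows that $\G$ maps onto $\Z/p$, in agreement with [O], [V]. Proposition \ref{trivial} is the only place where the arithmetic of $r$ is used.
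\end{remark}

\section{Triple points}\label{C}

\begin{dfn}\label{corner}
Let $y\in B\su V$, $|B|=r$. A \emph{corner of type $[y,B]$} is an interior point $p$ of $\Pi_y$, lying on no other page, near which the following holds.
\begin{enumerate}
\item For one letter $y'\in B-y$, the body $K_{y'}$ is a half-space bounded by $\al_{y'}$.
\item For the $k-1$ letters $x\in B-\{y,y'\}$, the bodies $K_x$ are one and the same half-space, bounded by $\be_x$.
\item The winding numbers in these half-spaces are 1, the page and the two boundary planes are transverse, and the bodies of letters outside $B$ miss $p$.
\end{enumerate}
The two walls cut a small square in $\Pi_y$, centered at $p$, into four quadrants. One of them lies in both half-spaces, and the opposite one, called \emph{empty}, lies in neither. Orient $\Pi_y$ as part of $S_y$. The corner is \emph{positive}, and is written $[y,B]$, if the boundary of the square enters the doubly covered quadrant through the $\al$-wall. Otherwise it is \emph{negative}, and is written $[y,B]^{-1}$.
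\end{dfn}

Let $J=[-1,1]$.

\begin{prop}\label{spheres}
If $r$ is not a prime power, then there are a family of spheres, pairwise disjoint embedded cubes $Q_y=D_y\times J$ in $\E-\Theta$ for $y\in V$, and arcs $\lambda_y$, with the following properties.
\begin{enumerate}
\item $D_y=D_y\times 0$ is a disc in the interior of $\Pi_y$, and no other point of any page lies in $Q_y$.
\item Every bad point of $f_0$ is a corner in the interior of some $D_y$.
\item $D_y$ is made of a central disc and a small square around each of its corners, each square being attached along an arc in the boundary of its empty quadrant. For $x\neq y$ we have $K_x\cap Q_y=R^0_x\times J$, where $R^0_x$ is the union of the half-squares given by Definition \ref{corner}.
\item The word obtained by reading the corners along $\pa D_y$ is trivial in $\Gamma_y$.
\item $\lambda_y$ joins $c$ to $D_y\times 1$. It misses all pages, and otherwise misses the cubes and the other arcs.
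\end{enumerate}
\end{prop}

\begin{proof}
\emph{The words.} Fix an $r$-element set $B_0$. By Proposition \ref{trivial}, $[B_0]$ is an integer combination of the defining relations of $\G$. Let $\omega_y$ be the concatenation of the $y$-relators and inverse $y$-relators used in this combination, with their multiplicities. Then $\omega_y=1$ in $\Gamma_y$.

In all the words together, each set $B$ occurs equally often with the two signs, except that $B_0$ has one extra positive occurrence. Set aside one positive occurrence $[v,B_0]$, and match the others in pairs $[y,B]$, $[y',B]^{-1}$. We may assume that $y\neq y'$ in every pair. Indeed, if $y=y'$, choose $z\in B-y$, append $[z,B][z,B]^{-1}$ to $\omega_z$, and replace the pair by two pairs.

We now build one \emph{piece} for $[v,B_0]$ and one for each pair, in disjoint balls.

\emph{The base piece.} A tetrahedron with base $\Theta$, on a given side of $\Theta$, is determined by its dihedral angles at $on$, $nc$, $oc$. Fix $0<\theta<\theta'<\pi/2$ and $v'\in B_0-v$. Assign tetrahedra to the letters of $B_0$, all on the same side, with angles
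\[
(\theta,\theta',\theta')\text{ for }v,\qquad
(\theta',\theta,\theta')\text{ for }v',\qquad
(\theta',\theta',\theta)\text{ for the others.}
\]
To the $k$ letters outside $B_0$ assign one tetrahedron on the opposite side. The boundaries form a family of spheres, which we orient so that the tetrahedra of $B_0$ have winding number 1.

Outside $\Theta$, the points lying in $r$ bodies are those of the tetrahedron with angles $(\theta,\theta,\theta)$. Of these, only the apex lies on a page and on walls of both kinds. It is a corner of type $[v,B_0]$. Passing to the mirror image if necessary, and orienting again as above, we make it positive. Its empty quadrant extends within $\Pi_v$ to the vertex $v$, without meeting other bodies.

Near its apex, each of the four tetrahedra is disjoint from the other three. So the edges $xn$ and $xo$ of each sphere contain segments near $x$ which are \emph{free}, meaning that they lie on the outer boundary of the piece, and in at most $k$ bodies.

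\emph{The exchange piece} for a pair $[y,B]$, $[y',B]^{-1}$. Take three convex polygons $P_y,P_{y'},P$ in a horizontal plane, placed as in the usual Venn diagram. Their intersection $T$ is a triangular region. Let $p_y$ be the vertex of $T$ on $\pa P_{y'}\cap\pa P$, and $p_{y'}$ the vertex on $\pa P_y\cap\pa P$. Choose functions $h_y,h_{y'}$ with values in $[1,2]$, such that $h_y>h_{y'}$ at $p_y$ and $h_{y'}>h_y$ at $p_{y'}$.

To $y$ assign the solid $\{(p,h):p\in P_y,\ h_y(p)\leq h\leq 3\}$, and similarly for $y'$. To each other letter of $B$ assign the solid $P\times[0,3]$. The bottom of each solid will become part of the page of its letter. The rest of its boundary will become part of the $\al$-wall for $y$ and $y'$, and part of the $\be$-wall for the other letters.

A point which lies in all $r$ solids and on a bottom has height $\max(h_y,h_{y'})$. If it also lies on walls of both kinds, then it is over $p_y$ or over $p_{y'}$. So there are exactly two such points. Once the solids are given winding number 1, these are corners of types $[y,B]$ and $[y',B]$. Their signs are opposite, since the two bottoms project to the plane with the same orientation, and $\pa T$ passes from $\al$ to $\be$ at one of the two vertices and from $\be$ to $\al$ at the other. Reflecting the piece if necessary, we obtain the required signs.

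The empty quadrant over $p_y$ extends, over $P_y-(P_{y'}\cup P)$, to a free segment in the boundary of the bottom. The same holds for $y'$. The bottom of $P\times[0,3]$ has free segments too.

\emph{Joining the pieces.} For each letter $x$, attach to its page in the base piece a disc, the \emph{tongue} of $x$, along a free segment of the edge $xn$. Consider each solid assigned to $x$ in an exchange piece. If it has an $\al$-wall, join the free segment just described to the boundary of the tongue by a band. If it has a $\be$-wall, join a free segment of its bottom to a free segment of the edge $xo$ by a band. The tongues and bands are embedded, and meet each other and the pieces only along their attaching segments, which are disjoint.

The new page $\Pi_x$ is the old one together with the tongue, the bands and the bottoms. The new wall $\al_x$ is the old one together with second copies of the tongue and of the bands attached to it, and the $\al$-walls of the solids. The wall $\be_x$ is formed in the same way from the remaining bands. All three are singular discs, $\Pi_x$ is embedded, and we have a family of spheres.

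The two copies of each tongue and band cancel in the cycle $S_x$. So $S_x$ is the sum of the boundaries of the solids of $x$, including its tetrahedron, with signs. Giving a band a half twist when necessary, we make every solid of an exchange piece have winding number 1. A point of a tongue or band lies in at most $k$ bodies. By Lemma \ref{three}, the only possible bad points are therefore the corners found above.

Attach the bands to the tongue of $y$ in the cyclic order prescribed by $\omega_y$. For $y=v$, the segment by which the tongue itself is attached takes the place of the occurrence set aside. Let $D_y$ consist of a disc in the tongue, with thin arms running through these bands and through the empty quadrants, and ending in small squares around the corners. Let $Q_y$ be a thin bicollar of $D_y$, chosen near each corner in the direction of the line where the two walls meet. Then (1)--(4) hold. The complement of the pieces, tongues, bands and cubes is connected. Both $c$ and the part of $D_y\times 1$ over the tongue are accessible from it, which gives (5).
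\end{proof}

\section{Local analysis}\label{D}

Fix a letter $y$, and let $D=D_y$, $U=V-y$. On $D$ we now see the half-squares $R^0_x$, whose walls cross at the corners. We will replace them by another picture with the same trace on $\pa D$. The new picture will depend on the color.

A \emph{patch} is a disc in $D$ with a color $i$ and a \emph{label} $t\in\Z^U$. It \emph{involves} the letter $x$ if $t_x\neq0$. Its boundary is divided into \emph{$\al$-arcs}, \emph{$\be$-arcs} and \emph{seams}. A point where an $\al$-arc of a patch meets a $\be$-arc of the same patch is a \emph{tip}. Patches will be glued along seams. A \emph{standard seam} for $\Lambda(t_1,\dots,t_k)$ is a segment along which the labels of the patches of color $i$ add up to $t_i$, with only $\al$-arcs at one end and only $\be$-arcs at the other. Traversed from its $\al$-end to its $\be$-end, it reads $\Lambda(t_1,\dots,t_k)$.

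We use the following configurations of patches and their mirror images. Unless stated otherwise, a configuration has one patch of each color $i$, with label $t_i$.

\emph{Strip.} All patches are the same rectangle. The top and bottom are standard seams, the left side is an $\al$-arc and the right side is a $\be$-arc.

\emph{Gate.} An $(i,\al)$-gate is a strip in which the patches of all colors other than $i$ are enlarged by a common bulge on the right side. The boundary of the bulge is divided by two tips into arcs of types $\be,\al,\be$. The \emph{passage} of the gate is a segment crossing from the left side to this middle $\al$-arc. An $(i,\be)$-gate is defined by exchanging $\al$ with $\be$ and left with right.

\emph{Sum}, for the relation (R1) in slot $i$. Take a convex hexagon $p_1\dots p_6$. The sides $p_1p_2$, $p_3p_4$, $p_6p_5$, each written with its $\al$-end first, are standard seams having $t$, $t'$, $t+t'$ in slot $i$. For each color $j\neq i$ the patch is the whole hexagon. Its side $p_6p_1$ is an $\al$-arc, $p_4p_5$ is a $\be$-arc, and $p_2p_3$ is a $\be$-arc followed by an $\al$-arc, with a tip at the midpoint. Color $i$ has two patches. One is $p_1p_2p_5p_6$, with label $t$, $\al$-arc $p_6p_1$ and $\be$-arc $p_2p_5$. The other is $p_3p_4p_5p_6$, with label $t'$, $\al$-arc $p_3p_6$ and $\be$-arc $p_4p_5$.

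\emph{Cap}, for (R2). All patches are the same triangle, whose sides are a standard seam, an $\al$-arc and a $\be$-arc.

\emph{Double cap}, for (R3) with $t_i=\one$. This is a cap in which the patch of color $i$ is replaced by a taller triangle on the same seam, containing the tip of the other patches in its interior.

\emph{Adapter}, for a positive corner of type $[y,B]$. Let $y'$ be as in Definition \ref{corner} and $A=B-\{y,y'\}$. Parametrize the part of $\pa D$ around the square so that the half-square of $A$ meets it in $[1,3]$, and the half-square of $y'$ meets it in $[2,4]$. Take coordinates in a collar, with $\pa D$ at height 1. Each color has two patches:
\begin{itemize}
\item The quadrilateral $(1,1),(3,1),(3,0),(2,0)$, with label $\one_A$. Its right side is a $\be$-arc. Its left side is a $\be$-arc above a tip and an $\al$-arc below it.
\item The quadrilateral $(2,1),(4,1),(3,0),(2,0)$, with label $y'$. Its left side is an $\al$-arc. Its right side is an $\al$-arc above a tip and a $\be$-arc below it.
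\end{itemize}
The horizontal sides are seams. On $\pa D$ the labels and the types of the arcs agree with the old picture. The bottom $[2,3]\times0$ is a standard seam for $\Phi(B-y)=[y,B]$. For a negative corner we use the mirror image.

\begin{prop}\label{diagram}
There is a system of patches in $D$, glued along standard seams and agreeing with the old picture on $\pa D$, and for each color $i$ there are connected graphs $G_i^\al,G_i^\be\su D$, called \emph{guides}, with a common point $q_i$, such that the following holds. The guide $G_i^\al$ meets every $\al$-arc, and $G_i^\be$ meets every $\be$-arc.

Call $p\in D$ \emph{critical} if it is a tip, or one of the $q_i$, or if for some $i\neq j$ it lies both on an $\al$-arc or $\al$-guide of color $i$ and on a $\be$-arc or $\be$-guide of color $j$. Then each critical point $p$ satisfies one of the following:
\begin{enumerate}
\item For some color, $p$ lies on no patch and no guide of that color.
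\item $p$ lies on no guide, and for some set $I$ of colors, the patches at $p$ with colors in $I$ together involve fewer than $|I|$ letters.
\item $p$ lies on no guide, and for some color, $p$ lies in just one patch of that color, is interior to it, and its label is $\one$.
\end{enumerate}
\end{prop}

\begin{proof}
Place an adapter at each corner square. By Proposition \ref{spheres}(4), their bottoms spell a word which is trivial in $\Gamma(U)$. So this word bounds a van Kampen diagram ([LS], Chapter V), which we draw in its dual form in the rest of $D$. It consists of disjoint discs, and of disjoint transversely oriented arcs labelled by generators. The arcs end on the discs or on the adapters, and around each disc one reads one of the relators (R1)--(R3) or its inverse.

Replace each disc by a sum, cap or double cap. Replace each arc by a \emph{ribbon}, consisting of a strip followed by the $(i,\al)$-gates and $(i,\be)$-gates for all $i$.

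By inspection, arcs of opposite types and different colors meet only at tips. The tips of a gate or a sum satisfy (1), with the distinguished color $i$. The tip of a cap satisfies (2), with $I$ the two slots which carry the same letter. In a double cap, the outer tip satisfies (1) and the inner tip satisfies (3). The tips of an adapter satisfy (2), with $I$ the set of all colors, since only $k-1$ letters or one letter are involved there. The guides will miss all tips.

Let $O$ be the complement in $D$ of all patches. Again by inspection, every arc contains a point of the frontier of $O$ which lies on no arc of the other type. For an arc not contained in this frontier, take the end of a standard seam. We choose one such point on each arc, away from the passages.

The complement of the adapters, sums and caps of both kinds is connected, and each ribbon can be crossed at its $(i,\al)$-passage. So the union of $O$ and the $(i,\al)$-passages is connected. Choose distinct points $q_1,\dots,q_k\in O$. Let $G_i^\al$ be a graph which runs in this union and joins $q_i$ to all the points chosen on $\al$-arcs. Define $G_i^\be$ in the same way.

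By general position, no point of $O$ lies on guides of more than two colors. Since $k\geq3$, all points of $O$ satisfy (1). At a chosen point of an arc, all arcs and guides have the same type. An $(i,\al)$-passage meets only one $\be$-arc, which has color $i$, and at that point there is no arc or guide of another color. The same holds with $\al$ and $\be$ exchanged. So the guides create no critical points outside $O$.
\end{proof}

\section{Dimension three}\label{E}

Assume that $r$ is not a prime power, so $k\geq5$. Take the family of spheres of Proposition \ref{spheres}, and apply Proposition \ref{diagram} to each $D_y$. We will change $f_0$ within the contractible set
\[
Z=\bigcup_y\,(Q_y\cup\lambda_y),
\]
so that the faces of color $i$ follow the patches of color $i$. The guides will ensure that this can be done without changing the topology of the faces.

Fix $y$, a color $i$ and a letter $x\neq y$, and write $D,Q,\lambda$ for $D_y,Q_y,\lambda_y$. Consider the patches of color $i$ which involve $x$. Let $X^\al$ be the union of their $\al$-arcs and $G_i^\al$. Let $X^\be$ be the union of their $\be$-arcs and $G_i^\be$. Let $X^\e$ consist of their tips and $q_i$. Then $X^\al$ and $X^\be$ are connected graphs, both containing $X^\e$. For $*=\al,\be,\e$ define
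\[
\Omega^*=(D\times\pa J)\cup(X^*\times J)\cup\lambda .
\]
The set $\Omega^\e$ is connected. The sets $\Omega^\al$ and $\Omega^\be$ have the homotopy type of the suspension of a connected graph, so they are simply connected.

Orient the patches as $D$, and orient $J$ so that $D\times J$ is positively oriented. Let $R$ be the 2-chain $\sum t_xP$, the sum running over the patches $P$ of color $i$, with $t$ the label of $P$. Let $a$ and $b$ be the parts of $\sum t_x\,\pa P$ contributed by the $\al$-arcs and by the $\be$-arcs. Define $R^0,a^0,b^0$ in the same way from the half-squares of $R^0_x$.

The standard seams cancel, and the two pictures agree on $\pa D$. Hence
\[
\pa(R-R^0)=(a-a^0)+(b-b^0),
\]
and $\pa(a-a^0)$ is supported on the tips. So the 1-cycle $e=\pa\big((a-a^0)\times J\big)$ is supported in $\Omega^\e$. Since $\Omega^\e$ is connected, there is a loop $\ell$ in $\Omega^\e$, based at $c$, whose chain is $e$. Define 2-chains in $\Omega^\al$ and $\Omega^\be$ respectively by
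\[
\tilde a=a\times J,\qquad \tilde b=b\times J+(R-R^0)\times\pa J .
\]
They satisfy
\begin{equation}\label{difference}
(\tilde a-a^0\times J)+(\tilde b-b^0\times J)=\pa\big((R-R^0)\times J\big).
\end{equation}
In particular $\pa\tilde a=\pa(a^0\times J)+e$ and $\pa\tilde b=\pa(b^0\times J)-e$.

The part of the disc $\al_x$ which is mapped into $Q$ consists of disjoint rectangles in its interior, with total chain $a^0\times J$. Their boundaries are mapped into $\Omega^\al$. Since $\Omega^\al$ is simply connected, we can map the rectangles anew into $\Omega^\al$, keeping their boundaries fixed, and we can span $\ell$ by a singular disc in $\Omega^\al$. The sum of these chains differs from $\tilde a$ by a 2-cycle of $\Omega^\al$. By the Hurewicz theorem the class of this cycle is spherical. So after adding a sphere to the spanning disc, the difference bounds in $\Omega^\al$. We do the same for $\be_x$, using $\Omega^\be$, $\tilde b$ and the reverse of $\ell$.

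Carry this out for every $y\neq x$. Prolong the edge $xc$ of $S_x$ by the loops $\ell$. Attach the spanning discs, at the vertex $c$, to the modified walls $\al_x$ and $\be_x$. The results are again singular discs. With the unchanged page $\Pi_x$ and with $\Theta$, they form a singular sphere $S_{i,x}$. By construction and by (\ref{difference}), for each $y\neq x$:
\begin{equation}\label{new}
\parbox{0.85\textwidth}{The edge $xc$ and the two walls of $S_{i,x}$ meet $D_y$ only within $X^\e$, $X^\al$, $X^\be$ respectively. At any point of $D_y$ outside $X^\al\cup X^\be$, the winding number of $S_{i,x}$ is the multiplicity of $R$.}
\end{equation}

Define $f$ on the 2-skeleton of $\Delta$ as $f_0$ was defined, but using the spheres $S_{i,x}$ on the faces whose only color is $c_i$. Faces with no color, and faces with no letter, are unchanged. The boundary of a triangle $xc_ic_j$ is mapped to the old edge $xc$, traversed back and forth, together with loops in $Z$. We contract it within that edge and $Z$. For 3-faces with at most one color, (\ref{chains}) holds with $S_{i,x}$ in place of $S_x$.

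\begin{prop}\label{good}
The map $f$ has no bad points.
\end{prop}

\begin{proof}
The images and the chains of the faces were changed only within $Z$, and every 2-cycle in $Z$ bounds in $Z$. So outside $Z$, each shadow for $f$ is contained in the corresponding shadow for $f_0$. All bad points of $f_0$ lie in $Z$, hence so do all bad points of $f$.

Suppose that $p\in Z$ lies in the shadows of pairwise disjoint faces $\sigma_0,\dots,\sigma_k$. One of them, say $\sigma_0$, has no color, so $p$ lies on a page. By Proposition \ref{spheres}(1),(5), we have $p\in D_y$ for some $y$. Since $p$ is interior to $\Pi_y$ and lies on no other page, $\sigma_0$ contains $y$, another letter, and a neutral vertex.

The other $k$ faces do not contain $y$, so their shadows can reach $p$ only if they contain a color. Thus each has exactly one color, say $c_l\in\sigma_l$. By (\ref{chains}) and (\ref{new}):
\begin{equation}\label{letters}
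\parbox{0.85\textwidth}{For $1\leq l\leq k$, either $p$ lies on a guide of color $l$, or $p$ lies in a patch of color $l$ which involves a letter of $\sigma_l$.}
\end{equation}

The faces $\sigma_1,\dots,\sigma_k$ have among them at most $2k-1$ letters and at most $k-1$ neutral vertices. So some $\sigma_i$ has at most one letter, and then $p$ lies on an $\al$-arc or $\al$-guide of color $i$. Also some $\sigma_j$ has no neutral vertex, and then $p$ lies on a $\be$-arc or $\be$-guide of color $j$. If $i=j$, then $\sigma_i$ is an edge $xc_i$, and $p$ is a tip or is $q_i$. In either case $p$ is critical, so one of the three alternatives of Proposition \ref{diagram} holds.

Alternative (1) contradicts (\ref{letters}). So does (2), since the faces $\sigma_l$, $l\in I$, are disjoint and would provide $|I|$ distinct letters. Suppose that (3) holds for the color $l$. By (\ref{new}), all spheres $S_{l,x}$ with $x\neq y$ miss $p$ and have winding number 1 around it. By (\ref{chains}), $p$ is then not in the shadow of $\sigma_l$, again a contradiction.
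\end{proof}

Together with Lemma \ref{winding}, this proves our main result:

\begin{thm}\label{t1}
For every $r\geq 2$ which is not a prime power, there is a continuous map $\Delta^{4(r-1)}\to\E$ under which no $r$ pairwise disjoint faces have a common image point.
\end{thm}

\section{Higher dimensions}\label{F}

\begin{thm}\label{t2}
Let $d\geq3$ and $r\geq2$. The topological Tverberg conjecture holds for $d$ and $r$ if and only if $r$ is a prime power. If $r$ is not a prime power, then there is an almost $r$-embedding $\Delta^N\to\R^d$ with
\[
N=(d+1)(r-1)+\left\lfloor\frac{d+1}{4}\right\rfloor-1 .
\]
\end{thm}

\begin{proof}
For prime powers the conjecture is the theorem of [O], [V]. For other $r$ we use joins, as in [L] and [BFZ]. A join of almost $r$-embeddings is an almost $r$-embedding. Indeed, a common image point of $r$ disjoint faces has positive weight in some factor, and gives a common image point of $r$ disjoint faces in that factor.

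Write $d+1=4m+s$ with $0\leq s\leq 3$, so $m\geq1$. Take the join of $m$ copies of the map of Theorem \ref{t1}, and $s$ copies of the constant map from a simplex with $r-1$ vertices to a point. The target lies in $\R^d$, and the source is a simplex with $(d+1)(r-1)+m$ vertices.
\end{proof}

For comparison, the almost $r$-embeddings constructed in [AKS] have
\[
N=(d+1)r-r\left\lceil\frac{d+2}{r+1}\right\rceil-2\ \leq\ (d+1)(r-1)+\frac{d+2}{r+1}-3,
\]
which is smaller than the value in Theorem \ref{t2} for all $d\geq3$ and $r\geq 6$.

We end with a question. If $q$ is the least prime power exceeding $r$, then by [O], [V] there is no almost $r$-embedding $\Delta^{4(q-1)}\to\E$. For $r=6$, the largest simplex admitting an almost $r$-embedding into $\E$ therefore has dimension between 20 and 23.

\begin{ques}
For $r$ not a prime power, what is the largest $N$ for which there is an almost $r$-embedding $\Delta^N\to\E$?
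\end{ques}

\end{document}
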